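# Coercivity of WENO Dissipation: Energy Stability and Convergence of the Jiang–Shu Scheme through Shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fifth-order weighted essentially non-oscillatory (WENO) scheme of Jiang and Shu is a standard method for hyperbolic conservation laws. Its reconstruction lacks the sign property, and the known energy estimates require a change of the weights or of the flux. Whether the original scheme is nonlinearly stable, and whether it converges after shocks form, have remained open.

We answer both questions for the semidiscrete scheme with global Lax–Friedrichs splitting, when the splitting coefficient is a sufficiently large, mesh-independent multiple of the wave-speed scale. The proof extends the localization principle of Li and Wu from ENO to WENO: the total WENO dissipation is equivalent to the sum of squared third differences, uniformly in the parameter $\varepsilon$ of the weights. We deduce energy decay for nonlinear fluxes. For Burgers' equation and a broad class of convex fluxes, we prove convergence to the entropy solution for all bounded periodic data, without assuming any bound on the numerical solution. A counterexample made of two null-mode blocks shows that energy decay does require an enlarged splitting coefficient.

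## 1. Introduction

Solutions of the scalar conservation law
$$u_t+f(u)_x=0,\qquad u(\cdot,0)=u_0\in L^\infty(\mathbb T),\qquad \mathbb T=\mathbb R/\mathbb Z, \tag{1.1}$$
develop shocks, and an entropy condition selects the relevant weak solution. WENO schemes [LOC, JS] approximate it by averaging several polynomial reconstructions, with weights that suppress stencils crossing a discontinuity.

We recall the scheme of [JS]. Let $h=1/N$. Sequences are $N$-periodic, and sums run over one period. For a sequence $v$, write
$$a_i=\mathrm Dv_i=v_{i+1}-v_i,\qquad d_i=\Delta a_i=a_{i-1}-2a_i+a_{i+1}.$$
The left trace at the interface $i+\frac12$ is
$$W_i^-(v)=\omega_0\frac{2v_{i-2}-7v_{i-1}+11v_i}6+\omega_1\frac{-v_{i-1}+5v_i+2v_{i+1}}6+\omega_2\frac{2v_i+5v_{i+1}-v_{i+2}}6 .$$
The weights sum to one and are proportional to $(\varepsilon+\beta_0)^{-2}$, $6(\varepsilon+\beta_1)^{-2}$, $3(\varepsilon+\beta_2)^{-2}$, where $\varepsilon>0$ and
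$$\begin{aligned}
\beta_0&=\tfrac{13}{12}(a_{i-1}-a_{i-2})^2+\tfrac14(3a_{i-1}-a_{i-2})^2,\\
\beta_1&=\tfrac{13}{12}(a_i-a_{i-1})^2+\tfrac14(a_i+a_{i-1})^2,\\
\beta_2&=\tfrac{13}{12}(a_{i+1}-a_i)^2+\tfrac14(3a_i-a_{i+1})^2 .
\end{aligned}$$
The right trace $W_i^+(v)$ is defined by reflection about $i+\frac12$. The scheme is
$$h\dot u_i+F_i-F_{i-1}=0,\qquad F_i=W_i^-\Big(\frac{f(u)+\alpha u}2\Big)+W_i^+\Big(\frac{f(u)-\alpha u}2\Big). \tag{1.2}$$
The splitting coefficient $\alpha\ge\max_i|f'(u_i)|$ is independent of $i$. It may be a constant or a locally Lipschitz function of the current grid values.

Jiang and Shu proved convergence for smooth solutions. Results that allow discontinuities concern other schemes:

- Yamaleev and Carpenter [YC] obtained energy stability for linear problems by adding a dissipation term. Fisher and Carpenter [FC] obtained entropy stability by correcting the flux.
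- The TeCNO schemes [FMT1] rely on the *sign property* $a_i(W_i^+-W_i^-)\ge0$. It holds for ENO and fails for the Jiang–Shu weights [FMT2]. Fjordholm and Ray [FR] designed new third-order weights that have it.
- Convergence theorems using WENO reconstruction exist for large-time-step Godunov-type and semi-Lagrangian methods [QS, CFR].
- Li and Wu [LW] announce convergence of entropy-stable ENO schemes. Wei and Shu [WS] prove convergence of damped discontinuous Galerkin methods for convex fluxes, assuming a uniform bound on the numerical solution.

To our knowledge, the following questions about (1.2) itself were open for every choice of $\alpha$.

> **(Q1)** *Does the scheme satisfy an energy inequality for arbitrary data?*
>
> **(Q2)** *For a convex flux, does it converge to the entropy solution after shocks form?*

There are two difficulties. The dissipation at an interface has no sign, and the nonlinear weights couple neighboring interfaces. Moreover, the dissipation vanishes on quadratic data, while the central part of (1.2) is not entropy conservative.

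Our approach comes from the solution of the ENO–TV conjecture by Li and Wu [LW]. They compare the adaptive ENO dissipation, from both sides, with a fixed finite-difference functional that vanishes on the same polynomial *null modes*. They then use discrete Gagliardo–Nirenberg inequalities for positive results, and join null-mode blocks for counterexamples. Their comparison starts from the termwise sign property. The main new step here is to prove such a comparison when that property fails.

### 1.1. Coercivity without the sign property

Define the *WENO dissipation functional*
$$Q(v)=\sum_ia_i\big(W_i^+(v)-W_i^-(v)\big).$$

**Theorem A (Localization of WENO dissipation).** *There is an absolute constant $C$ such that, for every periodic sequence $v$ and every $\varepsilon>0$,*
$$\frac1{3240}\sum_id_i^2\le Q(v)\le C\sum_id_i^2 .$$

This has a direct consequence for systems with entropy variables $v=(v^k)$. Subtract $\frac\alpha2(W^+(v)-W^-(v))$, computed componentwise, from an entropy-conservative flux. The total entropy then has derivative $-\frac\alpha2\sum_kQ(v^k)\le0$ for every $\alpha\ge0$, with the original weights and no sign switch.

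### 1.2. Energy stability and the splitting coefficient

For $f\in C^5(\mathbb R)$, define the wave-speed scale
$$K_f(U)=\max_{1\le j\le5}\ U^{j-1}\max_{|s|\le U}|f^{(j)}(s)| .$$
For linear advection and for Burgers' equation, it equals $\max_{|s|\le U}|f'(s)|$. Below, $U=\max_i|u_i|$.

**Theorem B (Energy stability).**

(i) *There are absolute constants $\Lambda_0,c>0$ such that, for all $f\in C^5$, $N$ and $\varepsilon>0$, solutions of (1.2) satisfy*
$$\frac{d}{dt}\,\frac h2\sum_iu_i^2\le-c\,\alpha\sum_i(\mathrm D^3u_i)^2$$
*whenever $\alpha>0$ and $\alpha\ge\Lambda_0K_f(U)$.*

(ii) *Let $f(u)=u$, $1\le\alpha\le\frac54$ and $\varepsilon>0$. For every sufficiently large $N$, there are data at which this derivative is strictly positive.*

Applying (i) along grid lines gives $L^2$ stability of the dimension-by-dimension scheme in any space dimension.

### 1.3. Convergence through shocks

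We consider fluxes $f\in C^5(\mathbb R)$ such that, for $r=1$ or some $r\ge3$, and for some $c_f,C_f>0$,
$$f''(s)\ge c_f(1+|s|)^{r-1},\qquad K_f(U)\le C_f(1+U)^r. \tag{1.3}$$
Every polynomial with $f''>0$ qualifies. So does every $C^5$ flux with $f''>0$ on a compact interval, after extension with $f''>0$ everywhere and $f''(s)=s^4$ for large $|s|$. If the interval contains the range of $u_0$, this extension does not change the entropy solution.

Let $u_h$ be the piecewise constant function with values $u_i$.

**Theorem C (Convergence to the entropy solution).** *Assume (1.3). Let $u_h(0)\to u_0\in L^\infty(\mathbb T)$ in $L^2$, and let $\varepsilon=\varepsilon(h)>0$ be arbitrary. Choose $\alpha$ so that*
$$\Lambda_0K_f(U)\le\alpha\le C_1(1+U)^r,$$
*with $C_1$ independent of $h$. Then (1.2) has a global solution. For every $T>0$, $u_h$ converges in $C([0,T];L^2(\mathbb T))$ to the Kruzhkov entropy solution of (1.1).*

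For Burgers' equation one may take $\alpha=\Lambda\max_i|u_i|$ with any $\Lambda\ge\Lambda_0$. In general one may take $\alpha=\Lambda(1+\max_i|f'(u_i)|)$, with $\Lambda$ large depending only on $f$.

The constant $\Lambda_0$ given by our proof is large, and we do not optimize it. The customary choice $\alpha=\max_i|f'(u_i)|$ is not covered. Theorem B(ii) answers (Q1) negatively for that choice, in the sense that the energy can increase, but it does not imply divergence.

### 1.4. Organization of the paper

Section 2 proves Theorem A from a three-point inequality, which is verified in Appendix A. Section 3 derives the local energy balance and Theorem B(i). Section 4 constructs the counterexample, Section 5 proves Theorem C, and Section 6 concludes.

## 2. Localized WENO dissipation and null modes

We first expand the traces about quadratic data. We then distribute the dissipation over half-cells and regroup it by interfaces.

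For a sequence $z$, let $z_i^*$ be the maximum of $|z_j|$ over a window around $i$. Its radius is an absolute constant that may increase from line to line. In Sections 2 and 3, the constants in $\lesssim$ and $O(\cdot)$ are absolute. For $0\le\nu\le1$, a *$\nu$-weight* is a positive periodic sequence $\varphi$ with $|\mathrm D\varphi_i|\le\nu\min(\varphi_i,\varphi_{i+1})$.

### 2.1. Expansion about the null modes

Put $B(x,y)=3\varepsilon+4x^2-5xy+4y^2$. With $x=a_{i-1}$ and $y=a_i$, the numbers $B_k=3(\varepsilon+\beta_k)$ are
$$B_0=B(x,y-d_{i-1}),\qquad B_1=B(x,y),\qquad B_2=B(x-d_i,y).$$
Set
$$\sigma_i=(B_1/B_0)^2,\quad \tau_i=(B_1/B_2)^2,\quad Z_i=6+\sigma_i+3\tau_i,\quad Z_i'=6+3\sigma_i+\tau_i .$$
The weights of $W_i^-$ are $(\sigma_i,6,3\tau_i)/Z_i$. Its first and third candidates differ from the second by $-d_{i-1}/3$ and $-d_i/6$. Comparing with the linear weights $(1,6,3)/10$, and reflecting, gives
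$$W_i^\pm(v)=\mathcal Cv_i\pm\Big(\frac{\Delta d_i}{60}+\mathcal N_i^\pm(v)\Big). \tag{2.1}$$
Here $\mathcal Cv_i=(v_{i-2}-8v_{i-1}+37v_i+37v_{i+1}-8v_{i+2}+v_{i+3})/60$, and
$$\begin{aligned}
\mathcal N_i^-&=\frac13\Big(\frac{\sigma_i}{Z_i}-\frac1{10}\Big)d_{i-1}+\frac12\Big(\frac{\tau_i}{Z_i}-\frac1{10}\Big)d_i,\\
\mathcal N_{i-1}^+&=\frac12\Big(\frac{\sigma_i}{Z_i'}-\frac1{10}\Big)d_{i-1}+\frac13\Big(\frac{\tau_i}{Z_i'}-\frac1{10}\Big)d_i .
\end{aligned}\tag{2.2}$$
As in [LW], a *null-mode block* is an interval on which $d=0$. In its interior the two traces agree.

With $\Gamma_i=a_id_{i+1}-a_{i+1}d_i$, we have $a_i\Delta d_i=d_i^2+\Gamma_i-\Gamma_{i-1}$. Hence
$$Q(v)=\sum_i\mathcal E_i(v),\qquad \mathcal E_i(v)=\frac{d_i^2}{30}+a_i(\mathcal N_i^-+\mathcal N_i^+). \tag{2.3}$$

**Lemma 2.1 (Quadratic vanishing and continuity).** *Uniformly in $\varepsilon$,*
$$|\mathcal N_i^\pm|\lesssim d_i^*,\qquad |a_i\mathcal N_i^\pm|\lesssim(d_i^*)^2 .$$
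*If the jumps of $\tilde v$ satisfy $|\tilde a_j-a_j|\le\theta|a_j|$ for all $j$, with $\theta\le\frac12$, and $\rho=\tilde d-d$, then*
$$|a_i|\,|\mathcal N_i^\pm(\tilde v)-\mathcal N_i^\pm(v)|\lesssim\theta(d_i^*)^2+d_i^*\rho_i^*+(\rho_i^*)^2 .$$

*Proof.* The parentheses in (2.2) are bounded, which gives the first estimate. Each is a fixed linear combination of $(\tau_i-1)/Z$ and $(\sigma_i-1)/Z$, where $Z\in\{Z_i,Z_i'\}$. For $a\in\{x,y\}$,
$$a\,\frac{\tau_i-1}Z=d_i\cdot\frac{a(8x-5y-4d_i)}{B_1+B_2}\cdot\frac{(1+\sqrt{\tau_i})^2}{Z}, \tag{2.4}$$
and a reflected identity holds for $\sigma_i$. The last two factors are bounded, because $B_1+B_2\gtrsim a_{i-1}^2+a_i^2+a_{i+1}^2$ and $Z\ge6+\tau_i$. Thus $a_i\mathcal N_i^\pm$ is a quadratic form in nearby values of $d$, with bounded coefficients.

Replacing $v$ by $\tilde v$ multiplies each $B_k$ by $e^{O(\theta)}$. It changes $a(8x-5y-4d_i)$ by $O(\theta)(B_1+B_2)$. The coefficients therefore change by $O(\theta)$. This bounds $\tilde a_i\mathcal N_i^\pm(\tilde v)-a_i\mathcal N_i^\pm(v)$ as required. Finally, $|(\tilde a_i-a_i)\mathcal N_i^\pm(\tilde v)|\le2\theta|\tilde a_i\mathcal N_i^\pm(\tilde v)|$. ∎

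### 2.2. Half-cells and the three-point inequality

Assign data $(y,w,e,\tau,\sigma)$ to the two halves of cell $i$:
$$\text{right half: }(a_i,a_{i-1},d_i,\tau_i,\sigma_i),\qquad \text{left half: }(a_{i-1},a_i,d_{i-1},\sigma_i,\tau_i).$$
In both cases $\tau=\big(B(w,y)/B(w-e,y)\big)^2$. Define
$$P=e^2+e\Big[30y\Big(\frac\tau{6+\sigma+3\tau}-\frac1{10}\Big)+20w\Big(\frac\tau{6+3\sigma+\tau}-\frac1{10}\Big)\Big]. \tag{2.5}$$
By (2.2), the two values of $P$ in cell $i$ add up to
$$d_{i-1}^2+d_i^2+60\big(a_i\mathcal N_i^-+a_{i-1}\mathcal N_{i-1}^+\big).$$
So $60Q$ is the sum of $P$ over all half-cells.

To separate the influence of $\sigma$, introduce
$$\mathsf A(\tau,\sigma)=\frac{\tau-1}{6+\sigma+3\tau},\qquad \mathsf A'(\tau,\sigma)=\frac{\tau-1}{6+3\sigma+\tau},$$
$$(\hat\sigma,c)=\begin{cases}(\sigma,1),&\tau>1,\\[1mm] \Big(1,\dfrac{90\tau}{(6+3\tau)(7+3\tau)}\Big),&\tau\le1.\end{cases}$$
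Put $A=\mathsf A(\tau,\hat\sigma)$ and $A'=\mathsf A'(\tau,\hat\sigma)$, and define
$$X=\max_{c_1,c_2\in[0,1]}|2c_1yA+c_2wA'|,\qquad \mathcal V=\big(1-\tfrac34c^2\big)e^2+e(21yA+18wA')-3X^2 .$$

**Lemma 2.2 (Decoupling within a cell).** *The sum of $P$ over the two halves of a cell is at least the sum of $\mathcal V$.*

*Proof.* If $\tau>1$, the bracket in (2.5) equals
$$21yA+18wA'-3y\,\mathsf A'(\sigma,\tau)-6w\,\mathsf A(\sigma,\tau).$$
If $\tau\le1$, it equals
$$21yA+18wA'-3c_1y\,\mathsf A'(\sigma,1)-6c_2w\,\mathsf A(\sigma,1),$$
where
$$c_1=\frac{10\tau(9+\sigma)}{(6+\sigma+3\tau)(7+3\tau)},\qquad c_2=\frac{10\tau(7+3\sigma)}{(6+3\sigma+\tau)(9+\tau)} .$$
Both coefficients are largest at $\sigma=0$. There $c_1=c$, and $c_2\le c$ reduces to $54\tau^2+138\tau\le192$.

Let a bar refer to the other half of the cell. In both cases the last two terms involve $\mathsf A,\mathsf A'$ at $(\sigma,\max(\tau,1))$. These values are multiples of $\bar A,\bar A'$ by factors in $[0,1]$, since $|\mathsf A|$ and $|\mathsf A'|$ decrease in their second argument. The two terms therefore have a sum of modulus at most $3c\bar X$. Use $3c|e|\bar X\le\frac34c^2e^2+3\bar X^2$ and add the estimates for the two halves. ∎

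The two half-cells adjacent to the interface $i+\frac12$ share $y=a_i$ and $e=d_i$. Their values of $w$ are $a_{i-1}$ and $a_{i+1}$. One of their contributions may be negative, but the other compensates.

**Lemma 2.3 (Three-point inequality).** *If $a_id_i\ne0$, the sum of $\mathcal V$ over the two half-cells adjacent to $i+\frac12$ is at least $d_i^2/54$.*

The proof is given in Appendix A.

### 2.3. Localization of the dissipation

**Theorem 2.4 (Weighted coercivity).** *For every $\nu$-weight $\varphi$ and every $\varepsilon>0$,*
$$\sum_i\varphi_i\mathcal E_i(v)\ge\Big(\frac1{3240}-C\nu\Big)\sum_i\varphi_id_i^2 .$$

*Proof.* Both sides are continuous in $v$, so we may assume that all $a_i$ and $d_i$ are nonzero. Group the terms of $60\sum\varphi_i\mathcal E_i$ by cells and apply Lemma 2.2. Then group the quantities $\mathcal V$ by interfaces and apply Lemma 2.3.

By (2.4), every term that is moved is $O((d_i^*)^2)$. Its weight changes by $O(\nu)\varphi_i$. The total error is $O(\nu)\sum\varphi_id_i^2$. ∎

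*Proof of Theorem A.* Take $\varphi=1$ and $\nu=0$ for the lower bound. The upper bound follows from (2.3) and Lemma 2.1. ∎

## 3. The local energy balance for nonlinear fluxes

We now show that, up to flux differences, all remaining energy production is of sixth order. Theorem 2.4 can then absorb it.

In this section $a,d$ refer to $u\not\equiv0$, and $K=K_f(U)$. Let $\eta(u)=u^2/2$ and $q'(u)=uf'(u)$, and set
$$\mu_i=\max_{j=1,2,3}\big((\mathrm D^ju)_i^*/U\big)^{1/j}\le2 .$$

### 3.1. The interpolation step

The next lemma is a weighted periodic form of the discrete Gagliardo–Nirenberg inequality used in [LW].

**Lemma 3.1 (Weighted interpolation).** *For every $\nu$-weight $\varphi$,*
$$U^2\sum\varphi_i\mu_i^6\lesssim\sum\varphi_id_i^2+U^2\nu^6\sum\varphi_i .$$

*Proof.* Normalize $U=1$ and put $b=\mathrm Da$. In $\varphi$-weighted norms, let $M_1=\|a\|_6$, $M_2=\|b\|_3$, $M_3=\|d\|_2$ and $\iota=\nu\|1\|_6$. Summation by parts gives
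$$M_1^6=-\sum u_{i+1}\mathrm D(\varphi a^5)_i,\qquad M_2^3=-\sum a_{i+1}\mathrm D(\varphi b|b|)_i .$$
By Hölder's inequality, $M_1^6\lesssim M_2M_1^4+\iota M_1^5$ and $M_2^3\lesssim M_1M_2M_3+\iota M_1M_2^2$. Hence
$$M_1^2\lesssim M_2+\iota^2,\qquad M_2^2\lesssim M_1M_3+\iota^2M_1^2 .$$
If $M_2\ge\iota^2$, these give $M_2^2\lesssim M_2^{1/2}M_3+\iota^2M_2$. In either case, $M_1^6+M_2^3\lesssim M_3^2+\iota^6$. ∎

### 3.2. The entropy defect of the central flux

We have
$$\mathcal Cv_i-\mathcal Cv_{i-1}=\sum_{\rho=1}^3c_\rho(v_{i+\rho}-v_{i-\rho}),\qquad (c_1,c_2,c_3)=\big(\tfrac34,-\tfrac3{20},\tfrac1{60}\big),$$
with
$$2\sum c_\rho\rho=1,\qquad \sum c_\rho\rho^3=\sum c_\rho\rho^5=0. \tag{3.1}$$

**Lemma 3.2 (Sixth-order defect).** *There is a periodic sequence $H^0$ such that*
$$u_i\big(\mathcal Cf(u)_i-\mathcal Cf(u)_{i-1}\big)=H^0_i-H^0_{i-1}+O(KU^2\mu_i^6)$$
*and $|H_i^0-q(u_{i+1})|\lesssim u_i^*K_f(u_i^*)a_i^*$.*

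*Proof.* Define
$$q^\sharp(u,v)=q(u)+q(v)-\tfrac12(v-u)(f(v)-f(u)),\qquad g(u,v)=\int_u^v\Big(s-\frac{u+v}2\Big)f'(s)\,ds .$$
Then $q^\sharp$ is symmetric and $u(f(v)-f(u))=q^\sharp(u,v)-2q(u)-g(u,v)$. The left side in the lemma is therefore $H_i^1-H_{i-1}^1-G_i$, where
$$H_i^1=\sum_\rho c_\rho\sum_{l=0}^{\rho-1}q^\sharp(u_{i-l},u_{i-l+\rho}),\qquad G_i=\sum_\rho c_\rho\big[g(u_i,u_{i+\rho})-g(u_i,u_{i-\rho})\big].$$
By (3.1), $H^1$ satisfies the stated consistency bound.

Taylor's formula gives
$$g(u,u+z)=\frac{f''(u)}{12}z^3+\frac{f'''(u)}{24}z^4+\frac{f^{(4)}(u)}{80}z^5+O(KU^{-4}z^6).$$
Write $z_\rho=u_{i+\rho}-u_i=p_1\rho+p_2\rho^2+\xi_\rho$, with $\xi_{\pm1}=0$. The quantities $p_1,p_2,\xi_\rho$ are $O(U\mu_i^j)$ with $j=1,2,3$ respectively. Call $j$ their order.

Expand $z_\rho^m$ for $m=3,4,5$. A monomial without $\xi$ has order equal to its power of $\rho$. If this is at most six, the monomial cancels in $G_i$, by parity or by (3.1). Every monomial containing $\xi$ has order at least six, except $3p_1^2\rho^2\xi_\rho$ in $z_\rho^3$. Consequently,
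$$G_i=\psi_i\sum_\rho c_\rho\rho^2(u_{i+\rho}-u_{i-\rho})+O(KU^2\mu_i^6),\qquad \psi_i=\tfrac1{16}f''(u_i)(a_{i-1}+a_i)^2 .$$
By (3.1), the sum annihilates cubic polynomials. It thus equals $\ell_i-\ell_{i-1}$, where $\ell_i$ is a fixed linear combination of nearby values of $d$. Now
$$\psi_i(\ell_i-\ell_{i-1})=\psi_{i+1}\ell_i-\psi_i\ell_{i-1}-\ell_i\,\mathrm D\psi_i,\qquad |\mathrm D\psi_i|\lesssim KU\mu_i^3 .$$
The sequence $H_i^0=H_i^1-\psi_{i+1}\ell_i$ has both required properties. ∎

### 3.3. The full scheme

**Proposition 3.3 (Local energy balance).** *There are absolute constants $\Lambda_0,\nu_0,c>0$ with the following property. If $\alpha>0$ and $\alpha\ge\Lambda_0K$, then*
$$h\frac d{dt}\eta(u_i)+H_i-H_{i-1}=-\pi_i \tag{3.2}$$
*for periodic sequences $H,\pi$. For every $\nu$-weight with $\nu\le\nu_0$,*
$$\sum|\pi_i|\lesssim\alpha\sum d_i^2,\qquad \sum\varphi_i\pi_i\ge c\alpha\sum\varphi_id_i^2-C\alpha U^2\nu^6\sum\varphi_i . \tag{3.3}$$
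*Moreover, with $E_i=K_f(u_i^*)a_i^*+\alpha d_i^*$,*
$$|F_i-f(u_i)|\lesssim E_i,\qquad |H_i-q(u_{i+1})|\lesssim u_i^*E_i . \tag{3.4}$$

*Proof.* A nonzero factor can be taken out of $W^\pm$ if $\varepsilon$ is divided by its square. Set $w^\pm=u\pm f(u)/\alpha$, and compute $\mathcal N^\pm$ and $\mathcal E$ with the parameter $4\varepsilon/\alpha^2$. By (2.1),
$$F_i=\mathcal Cf(u)_i-\frac\alpha2J_i,\qquad J_i=\frac{\Delta d_i}{30}+\mathcal N_i^-(w^+)+\mathcal N_i^+(w^-).$$
Lemma 2.1 gives $\alpha|J_i|\lesssim E_i$.

Put $\theta=K/\alpha$, and assume $\Lambda_0\ge2$. Then $|\mathrm Dw_j^\pm-a_j|\le\theta|a_j|$. A second-order Taylor expansion of $f$ at $u_i$ gives $|\mathrm D^3f(u)_i|\lesssim KU\mu_i^3$. The continuity estimate of Lemma 2.1 therefore yields
$$a_iJ_i=\mathcal E_i(u)+\tfrac1{30}(\Gamma_i-\Gamma_{i-1})+O(\theta U^2\mu_i^6).$$

Multiply (1.2) by $u_i$. Use Lemma 3.2 and the identity $u_i(J_i-J_{i-1})=u_{i+1}J_i-u_iJ_{i-1}-a_iJ_i$. We obtain (3.2) and (3.4) with
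$$H_i=H_i^0-\frac\alpha2u_{i+1}J_i+\frac\alpha{60}\Gamma_i,\qquad \pi_i=\frac\alpha2\mathcal E_i(u)+O(KU^2\mu_i^6).$$
For small $\nu_0$ and large $\Lambda_0$, the bounds (3.3) follow from Lemma 2.1, Theorem 2.4 and Lemma 3.1. ∎

*Proof of Theorem B(i).* Sum (3.2) and use (3.3) with $\varphi=1$ and $\nu=0$. ∎

## 4. Small splitting coefficients: a counterexample from null-mode blocks

Theorem A concerns the sum of two one-sided dissipations. We show that one of them can be negative at a junction of two null-mode blocks.

*Proof of Theorem B(ii).* For $f(u)=u$, formula (2.1) gives
$$\frac d{dt}\,h\sum u_i^2=-(\alpha+1)Q^--(\alpha-1)Q^+,\qquad Q^\pm=\sum\Big(\frac{d_i^2}{60}+a_i\mathcal N_i^\pm\Big).$$
Here $Q^\mp$ is computed with the parameter $4\varepsilon/(\alpha\pm1)^2$, and the second term is absent if $\alpha=1$. Multiplying the data by a large number has the same effect on the sign as letting these parameters tend to zero.

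Choose periodic functions $g_1,g_2$ that are smooth away from $0$ and equal $\min(x,0)^2$ and $\max(x,0)$ near $0$. Set
$$u_i=N^2g_1(i/N)+Ng_2(i/N).$$
Near the origin, $u_i=i^2$ for $i\le0$ and $u_i=i$ for $i\ge0$. Thus $(a_{-1},a_0,a_1)=(-1,1,1)$ and $d_0=-2$, and all other nearby $d_i$ vanish. Elsewhere $d_i=O(1/N)$. By Lemma 2.1, those indices contribute $O(1/N)$ to $Q^\pm$, uniformly in $\varepsilon$.

As the parameters tend to zero, $(\sigma_0,\tau_0)\to(1,\frac{169}9)$ and $(\sigma_1,\tau_1)\to(\frac9{625},1)$. By (2.2), the contributions of the junction to $Q^-$ and $Q^+$ tend respectively to
$$\frac1{15}-\Big(\frac{169}{570}-\frac1{10}\Big)-\frac23\Big(\frac1{626}-\frac1{10}\Big)<-0.064,$$
$$\frac1{15}+\frac23\Big(\frac{169}{250}-\frac1{10}\Big)-\Big(\frac9{4402}-\frac1{10}\Big)<0.549 .$$
Finally, $0.064(\alpha+1)>0.549(\alpha-1)$ for $1\le\alpha\le\frac54$. ∎

## 5. Convergence to the entropy solution

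No maximum principle is available, so we work in $L^p$ with $p=r+3$. We estimate the flux errors in terms of this norm, bound the norm by an interaction identity, and identify the limit.

Sequences are now viewed as step functions on $\mathbb T$, and $\iint$ denotes integration over $\mathbb T\times(0,T)$. Constants may depend on $f$, $C_1$, $T$ and $\sup_h\|u_h(0)\|_2$.

The right side of (1.2) is locally Lipschitz, and the zero solution is stationary. For any other solution, (1.3) gives $\alpha\gtrsim U^r>0$. Proposition 3.3 then yields global existence and
$$\|u_h(t)\|_2\lesssim1,\qquad U\lesssim h^{-1/2},\qquad \iint\alpha d^2\lesssim h,\qquad \int_0^T\sum|\pi_i|\,dt\lesssim1 . \tag{5.1}$$

### 5.1. Flux errors without a uniform bound

Set $z=1+u^*$, $M=\iint z^p$ and $\omega=1/(6p)$. Note that $T\le M<\infty$.

**Lemma 5.1 (Flux errors).** *Uniformly in $m\in\mathbb Z$,*
$$\int_0^Th\sum_iz_{i+m}^2E_i\,dt\lesssim h^\omega M .$$

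*Proof.* We have $E\lesssim z^ra^*+\alpha d^*$. Since $|d|^p\lesssim U^{r+1}d^2\lesssim U\alpha d^2$, the bounds (5.1) give $\iint|d|^p\lesssim h^{1/2}$.

In any shift-invariant norm, $\|\mathrm Dv\|\le\frac2k\|v\|+\frac k2\|\mathrm D^2v\|$ for all integers $k\ge1$. This gives Landau's inequality $\|\mathrm Dv\|^2\lesssim\|v\|\|\mathrm D^2v\|$. Applying it twice in space-time,
$$\|a\|_{L^p}\lesssim\|u_h\|_{L^p}^{2/3}\|d\|_{L^p}^{1/3}\lesssim h^\omega M^{1/p}.$$
By Hölder's inequality, the term $z^ra^*$ contributes $O(h^\omega M)$.

By Cauchy–Schwarz and (5.1), the term $\alpha d^*$ contributes at most
$$C\Big(\int_0^Th\alpha\|z\|_4^4\,dt\Big)^{1/2}.$$
Let $Z(t)=\|z\|_p^p\ge1$. If $r=1$, then $h\alpha\|z\|_4^4\lesssim h^{1/2}Z$. If $r\ge3$, then $\alpha\lesssim(Z/h)^{r/p}$, and interpolation with $L^2$ gives $\|z\|_4^4\lesssim Z^{2/(r+1)}$. Since $\frac rp+\frac2{r+1}\le1$, we get $h\alpha\|z\|_4^4\lesssim h^{3/p}Z$. In both cases the contribution is $O(h^\omega M)$. ∎

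### 5.2. Higher integrability and compactness

We use a discrete form of the interaction method of Golse and Perthame [GP]; see [KT] for related estimates for first-order schemes. By (1.3),
$$\begin{aligned}\Theta(u,v)&:=(v-u)(q(v)-q(u))-(f(v)-f(u))(\eta(v)-\eta(u))\\&=\frac12\int_u^v\!\!\int_u^v(s-s')(f'(s)-f'(s'))\,ds\,ds'\gtrsim|v-u|^p .\end{aligned}\tag{5.2}$$

**Proposition 5.2 (Compactness and one entropy inequality).** *Every sequence $h\to0$ has a subsequence along which $u_h$ converges in $L^p(\mathbb T\times(0,T))$. The limit $u$ belongs to $L^\infty(0,T;L^2)$, is a weak solution of (1.1), and satisfies $\eta(u)_t+q(u)_x\le0$. Along this subsequence, $F\to f(u)$ in $L^1$.*

*Proof.* For $1\le m\le N$, write $\delta v_i=v_{i+m}-v_i$ and $Y_i=h\sum_{j=i+1}^{i+m}u_j$. Then
$$\dot Y_i=-\delta F_i,\qquad \mathrm DY_i=h\,\delta u_{i+1},\qquad |Y_i|\lesssim(mh)^{1/2}.$$
By (3.2),
$$\frac d{dt}\,h\sum Y_i\,\delta\eta(u)_i=h\sum\big(\delta u_{i+1}\,\delta H_i-\delta F_i\,\delta\eta(u)_i\big)-\sum Y_i\,\delta\pi_i .$$
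Integrate in time. Replace $F_i$ by $f(u_i)$ and $H_i$ by $q(u_{i+1})$, estimating the errors by (3.4) and Lemma 5.1. With (5.1) and (5.2), this gives
$$\iint|u_h(x+mh,t)-u_h(x,t)|^p\lesssim(mh)^{1/2}+h^\omega M. \tag{5.3}$$
Average over $m$ and apply Jensen's inequality. The mean of $u_h$ is bounded, so $M\lesssim1+h^\omega M$. Hence $M\lesssim1$ for small $h$.

Lemma 5.1 now shows that both errors in (3.4) tend to zero in $L^1$. In particular, $F$ is bounded in $L^1$. By (1.2), the spatial mollifications of $u_h$ at a fixed scale $\ell$ are bounded in $W^{1,1}\cap L^\infty$, hence precompact in $L^p$. By (5.3), their $L^p$ distance from $u_h$ is $O(\ell^{1/(2p)})+o(1)$ as $h\to0$. This proves compactness.

The functions $f,\eta,q$ grow more slowly than $|u|^p$. Along a convergent subsequence, therefore, $F\to f(u)$ and $H\to q(u)$ in $L^1$, and $u$ is a weak solution with datum $u_0$.

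Let $\phi\ge0$ be a test function on $\mathbb T\times(0,T)$, and let $\beta>0$. Then $\varphi_i=\phi(ih,t)+\beta$ is a $\nu$-weight with $\nu\le C_\beta h$. By (3.3) and (5.1),
$$\int_0^T\sum\phi(ih,t)\pi_i\,dt\ge-C\beta-C_\beta h^5\int_0^T\alpha U^2\,dt\ge-C\beta-C_\beta h^4M.$$
Test (3.2) with $\phi$, and let $h\to0$ and then $\beta\to0$. This gives the entropy inequality. ∎

### 5.3. Identification of the limit

For convex fluxes, one entropy inequality selects the entropy solution [P, DOW]. Our limit is not yet known to be bounded, so we include the argument of De Lellis, Otto and Westdickenberg [DOW], adapted to (1.3).

We use two classical facts. First, for continuous $G$, a bounded uniformly continuous viscosity solution of $V_t+G(V_x)=0$ is determined by its initial value [CL]. Second, for smooth uniformly convex $f$ and bounded $u_0$, the Hopf–Lax formula gives a Lipschitz viscosity solution of $V_t+f(V_x)=0$ with $V_x(\cdot,0)=u_0$, whose $x$-derivative is the entropy solution [E, §§3.4, 10.3].

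*Proof of Theorem C.* Let $u$ be a limit from Proposition 5.2. Define $V$ on $\mathbb R\times[0,T]$ by
$$V_x=u,\qquad V_t=-f(u),\qquad V(x,0)=\int_0^xu_0 .$$
The bounds $V_x\in L^\infty(0,T;L^2)$ and $V_t\in L^1$ make $V$ continuous. By Jensen's inequality, its mollifications are classical subsolutions of $V_t+f(V_x)=0$. Hence $V$ is a viscosity subsolution.

Suppose that $\zeta$ is smooth and that $V-\zeta$ has a strict local minimum, equal to $0$, at an interior point $(x_0,t_0)$. For small $\beta>0$, define $\phi=(\beta-V+\zeta)_+$ near this point and extend it by zero. Let $\langle\cdot\rangle$ be the average over the open set $\{\phi>0\}$, which shrinks to $(x_0,t_0)$ as $\beta\to0$. Since $\nabla\phi$ has integral zero,
$$\langle u\rangle=\langle\zeta_x\rangle,\qquad \langle f(u)\rangle=-\langle\zeta_t\rangle .$$

We have $\phi_x\in L^p$ and $\phi_t\in L^{p/(r+1)}$, while $q(u)$ and $\eta(u)$ lie in the respective dual spaces. By mollification, $\phi$ is admissible in the entropy inequality. Thus $\langle uq-\eta f\rangle\le\langle\eta\zeta_t+q\zeta_x\rangle$. Averaging (5.2) in both arguments, we obtain
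$$\begin{aligned}
\langle|u-\langle u\rangle|^p\rangle&\lesssim\langle uq-\eta f\rangle-\langle u\rangle\langle q\rangle+\langle\eta\rangle\langle f\rangle\\
&\le\big\langle\eta(\zeta_t-\langle\zeta_t\rangle)+q(\zeta_x-\langle\zeta_x\rangle)\big\rangle\le o(1)\big(1+\langle|u|^p\rangle\big).
\end{aligned}$$
Since $\langle u\rangle\to\zeta_x(x_0,t_0)$, it follows that $\langle|u-\zeta_x(x_0,t_0)|^p\rangle\to0$. Therefore $\zeta_t+f(\zeta_x)=0$ at $(x_0,t_0)$, and $V$ is also a supersolution.

Apply uniqueness to the periodic function $V-x\int_{\mathbb T}u_0$. It shows that $u$ is the entropy solution. Hence the whole family $u_h$ converges in $L^p$, for every $T$.

Because $F\to f(u)$ in $L^1$, we have $u_h(t)\rightharpoonup u(t)$ in $L^2$, uniformly on $[0,T]$. The functions $t\mapsto\|u_h(t)\|_2$ are nonincreasing. They converge at $t=0$, and in measure on $(0,T+1)$, to the continuous function $\|u(t)\|_2$. They thus converge uniformly on $[0,T]$. Since $u\in C([0,T];L^2)$, the two statements together give convergence in that space. ∎

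## 6. Conclusion

The localization principle does not need a pointwise sign property. For the Jiang–Shu weights, negative contributions are compensated across each interface, and the total dissipation controls the third differences. Interpolation then absorbs the entropy defect of the central flux. This gives energy stability and convergence through shocks once the splitting coefficient is large enough, while a junction of two null modes rules out energy decay at the minimal coefficient.

The optimal threshold for energy decay remains to be found. Convergence at $\alpha=\max_i|f'(u_i)|$, the effect of explicit time stepping, and the analogue of Theorem A at higher orders also remain open.

## Appendix A. Proof of the three-point inequality

### A.1. Normalization and elementary bounds

Divide the data by $y$ and $\varepsilon$ by $y^2$, so that $y=1$. Label the two half-cells by $\pm$ so that $\delta=w_+-w_-\ge0$. Then $e=w_++w_--2$. Let
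$$b(w)=4w^2-5w+4=\frac{(8w-5)^2+39}{16}.$$
For each half-cell, define
$$m=w-\frac e2,\qquad \gamma=8m-5,\qquad S=6\varepsilon+b(w)+b(w-e),\qquad \kappa=\frac\gamma S,\qquad z=\sqrt\tau .$$
Then
$$m_\pm=1\pm\frac\delta2,\quad \gamma_\pm=3\pm4\delta,\quad S_\pm=6\varepsilon+6\pm3\delta+2\delta^2+2e^2,\quad \frac{z-1}{z+1}=e\kappa .$$
Consequently,
$$\lambda:=\frac Ae=\frac{\kappa(1+z)^2}{6+\hat\sigma+3z^2},\qquad \lambda':=\frac{A'}e=\frac{\kappa(1+z)^2}{6+3\hat\sigma+z^2},$$
$$V:=\frac{\mathcal V}{e^2}=1-\tfrac34c^2+21\lambda+18w\lambda'-3\chi^2 .$$
Here $\chi=|2\lambda+w\lambda'|$ if $w\ge0$, and $\chi=\max(2|\lambda|,|w\lambda'|)$ if $w<0$. We must show that $V_++V_-\ge\frac1{54}$.

From $8S\ge\gamma^2+39+16e^2$ we get
$$|\kappa|\le\frac23,\qquad |m\kappa|\le\frac{|\gamma|(|\gamma|+5)}{\gamma^2+39}\le\frac76 .$$
Since $|e\kappa|<1$, also $|w\kappa|\le\frac53$. Cauchy–Schwarz now gives
$$|\lambda|\le\tfrac12|\kappa|\le\tfrac13,\qquad |w\lambda'|\le\tfrac76|w\kappa|\le2,\qquad \chi\le\tfrac83 . \tag{A.1}$$

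Suppose that $\tau\le1$. From $(6+3\tau)(7+3\tau)\ge33+57\tau\ge2\sqrt{1881\tau}$ we get $c^2\le\frac{10}9\tau$. Hence
$$1-\tfrac34c^2\ge\frac\tau6+\frac{9(1-\tau)}{9+\tau}=\frac\tau6-9e\lambda'.$$
Thus, for $\tau\le1$,
$$V\ge\frac\tau6+21\lambda+18m\lambda'-3\chi^2,\qquad |\lambda'|\le|\lambda|=\frac{(1+z)^2}{7+3z^2}|\kappa|\le\frac25|\kappa| . \tag{A.2}$$

Finally, put $m^\circ=\max(m,0)$. Then
$$\big(1+\tfrac56m^\circ\big)|\kappa|\le\tfrac23\qquad\text{if }\gamma<0. \tag{A.3}$$
For $m>0$ this follows from $S\ge2b(m)$ and $8b(m)-(5-8m)(6+5m)=72m^2-17m+2>0$.

### A.2. Half-cells with $e<0\le\gamma$

Here $z\le1$, $\lambda\ge\lambda'\ge0$, $m\ge\frac58$ and $w<m$. Put
$$g=(1+z)\kappa=\frac\gamma{3\varepsilon+b(w-e)},\qquad Y=2\lambda+m\lambda' .$$
If $w\ge0$, then $\chi\le Y$. If $w<0$, then $b(w-e)\ge b(w)\ge4w^2$ and $\lambda'\le g/5$, so $w^2\lambda'\le\gamma/20\le2m/5$. In both cases $\chi^2\le Y\max(Y,\frac25)$. Moreover,
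$$(2+m)\kappa\le\frac{\gamma(\gamma+21)}{\gamma^2+39}\le\frac73 .$$
By (A.2),
$$V\ge\frac\tau6+(21-2\vartheta)\lambda+(18-\vartheta)m\lambda'\qquad\text{whenever }\ \vartheta\ge\max\Big(\frac{7(1+z)^2}{7+3z^2},\frac65\Big). \tag{A.4}$$
The value $\vartheta=2.8$ is always allowed, so $V\ge\tau/6$.

For the half-cell $+$, we have $m=1+\delta/2$, and (A.4) gives the following bounds.

| range of $z$ | $\vartheta$ | $\lambda/g\ge$ | $\lambda'/g\ge$ | $V_+/g\ge$ |
|---|---|---|---|---|
| $[1/2,1]$ | $2.8$ | $6/31$ | $6/37$ | $5.4+7\delta/6$ |
| $[1/3,1/2]$ | $2.04$ | $2/11$ | $6/41$ | $5.4+7\delta/6$ |
| $(0,1/3]$ | $1.7$ | $1/7$ | $1/9$ | $4.3+0.9\delta$ |

Since $g\le\frac23(1+z)$, it follows that
$$V_++\frac15\ge g_+\cdot\begin{cases}(33+7\delta)/6,&z_+\ge1/3,\\ 0.9\,(5+\delta),&z_+\le1/3.\end{cases}\tag{A.5}$$

### A.3. The four cases

**Case 1: $\delta\le\frac34$ and $e>0$.** Both half-cells have $w>0$, $\lambda,\lambda'\ge0$ and $c=1$. By (A.1), $3\chi^2\le8(2\lambda+w\lambda')$. Hence $V_\pm\ge\frac14$.

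**Case 2: $\delta\le\frac34$ and $e<0$.** Section A.2 gives $V_\pm\ge\tau_\pm/6$. Since $0\le\gamma_-\le3$,
$$|e\kappa_-|\le\frac{\gamma_-}{\sqrt{\gamma_-^2+39}}<\frac12 .$$
Thus $z_->\frac13$ and $V_-\ge\frac1{54}$.

**Case 3: $\delta>\frac34$ and $e>0$.** The half-cell $+$ has $z>1$ and $w>m>1$. Here $b(w)\le4w^2$, while $B(\cdot,w)\ge3\varepsilon+\frac{39}{16}w^2$. Hence $\sigma\le(64/39)^2<3$, which gives $\lambda\ge\kappa/3$ and $\lambda'\ge\kappa/4$. So
$$\chi\ge\chi_0:=\kappa\Big(\frac23+\frac m4\Big),\qquad \chi_0\le\frac49+\frac7{24}<\frac34 .$$
Since $\chi+\chi_0\le\frac72$, we have $\frac{21}2\chi-3\chi^2\ge\frac{21}2\chi_0-3\chi_0^2\ge\frac{33}4\chi_0$. Using $\kappa_+\le\frac23$ in the last step,
$$\begin{aligned}V_+&=\frac14+\frac{21}2\chi-3\chi^2+\frac{15}2w\lambda'\\&\ge\frac14+\kappa_+\Big(\frac{11}2+\frac{63}{16}m_+\Big)\ge\frac1{20}+\kappa_+(9.7+1.96\delta).\end{aligned}$$

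The half-cell $-$ has $z<1$ and $\lambda,\lambda'<0$. Put $Y=\frac25(2+m^\circ)|\kappa|$, so that $Y\le\frac8{15}$ by (A.3).

- If $w\ge0$, then $\chi\le Y+\frac1{18}$, because $e|\lambda'|\le\frac19$.
- If $w<0$, then $m<w$ and $\chi^2\le Y^2+(w\lambda')^2$. By (A.1), $3(w\lambda')^2\le18m\lambda'$.

Since $3(Y+\frac1{18})^2\le2Y+\frac1{108}$, in both cases (A.2) yields
$$V_-\ge-(10+8m_-^\circ)|\kappa_-|-\frac1{108},\qquad 10+8m_-^\circ=\max(10,18-4\delta).$$

We have $S_+/S_-=1+6\delta/S_-\le1+6/(4\sqrt3-3)<2.53$. The expression
$$(9.7+1.96\delta)(4\delta+3)-2.53\max(10,18-4\delta)(4\delta-3)$$
equals one of
$$7.84\delta^2-56.52\delta+105,\qquad 48.32\delta^2-167.84\delta+165.72 .$$
Both have negative discriminant. Therefore $V_++V_-\ge\frac1{20}-\frac1{108}>\frac1{54}$.

**Case 4: $\delta>\frac34$ and $e<0$.** The half-cell $-$ has $z>1$, $\lambda,\lambda'<0$ and $w<m<\frac58$. We claim that
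$$L:=\frac14-V_-=21|\lambda|+18w|\lambda'|+3\chi^2\le\frac{128|\kappa_-|}{b(2-w_-)} . \tag{A.6}$$

*Suppose that $w\ge0$.* Then $z\le64/39$, so $\tau<3$ and $|\lambda'|\le\frac53|\lambda|$. By (A.1) and (A.3), $\chi\le\frac23$. Hence $L\le25|\lambda|+20w|\lambda'|\le\frac{25}2(1+\frac43w)|\kappa|$. The claim follows from
$$\big(1+\tfrac43w\big)b(2-w)=10+\tfrac13(7w-32w^2+16w^3)\le10+\tfrac13(7w-22w^2)<10.2 .$$

*Suppose that $w=-\xi<0$.* If $\xi|\lambda'|\ge2|\lambda|$, then (A.1) gives $L\le21|\lambda|-12\xi|\lambda'|\le0$. Otherwise $3\chi^2=12\lambda^2\le4|\lambda|$, so
$$L\le\mathcal L(\xi),\qquad \mathcal L(s):=25|\lambda|-18s|\lambda'| .$$
Apply the inequality $\frac{x^2}k-\frac{y^2}l\le\frac{(x-y)^2}{k-l}$, valid for $k>l>0$, with $k=3(6+\sigma+3z^2)$ and $l=6+3\sigma+z^2$. For all $s\ge0$ it gives
$$\mathcal L(s)\le|\kappa|\frac{(1+z)^2}{12+8z^2}\big(\sqrt{75}-\sqrt{18s}\big)^2\le\frac58\big(5-\sqrt{6s}\big)^2|\kappa| .$$
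There are three ranges of $\xi$.

- If $\xi\ge\frac{25}6$, then $\mathcal L(\xi)\le\mathcal L(\frac{25}6)\le0$.
- If $\frac16\le\xi\le\frac{25}6$, put $\rho=\sqrt{6\xi}\in[1,5]$. Then $b(2+\xi)\le(2\rho^2+19)^2/36$, and $(5-\rho)(2\rho^2+19)$ decreases from $84$ to $0$. Hence $b(2+\xi)\mathcal L(\xi)\le122.5|\kappa|$.
- If $\xi\le\frac16$, interpolate linearly between $\mathcal L(0)\le\frac{25}2|\kappa|$ and $\mathcal L(\frac16)\le10|\kappa|$. Then use $(\frac{25}2-15\xi)(10+11\xi+4\xi^2)\le125$.

This proves (A.6).

Let $S^\circ=S_--6\varepsilon=6-3\delta+2\delta^2+2e^2$. Since $w_+-e=2-w_-$ and $z_+<1$, we have $S^\circ\le S_+-6\varepsilon\le2b(2-w_-)$. It follows that $(3\varepsilon+b(2-w_-))S^\circ\le b(2-w_-)S_-$, so (A.6) implies
$$L\le g_+\frac{128(4\delta-3)}{(4\delta+3)S^\circ}. \tag{A.7}$$

If $z_+\le\frac13$, then $|e|\kappa_+\ge\frac12$. This gives $39+16e^2\le16|e|\gamma_+-\gamma_+^2\le64e^2$, and hence $S^\circ\ge2\delta^2-3\delta+\frac{61}8$.

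To compare (A.7) with (A.5), put $x=\delta-\frac32>-\frac34$. Expansion gives
$$\begin{aligned}
&(33+7\delta)(4\delta+3)(2\delta^2-3\delta+6)-768(4\delta-3)\\
&\qquad=45-475.5x+1662x^2+558x^3+56x^4,\\[1mm]
&16\big[(5+\delta)(4\delta+3)\big(2\delta^2-3\delta+\tfrac{61}8\big)-143(4\delta-3)\big]\\
&\qquad=273-2074x+4040x^2+1312x^3+128x^4 .
\end{aligned}$$
Both polynomials are positive. For $x\ge0$, their first three terms form a quadratic with negative discriminant. For $-\frac34<x<0$, the linear term is positive and the quadratic term dominates the cubic one.

Since $0.9\cdot143>128$, we obtain $V_++\frac15\ge L$ in both ranges of $z_+$. Thus $V_++V_-\ge\frac1{20}$. This completes the proof of Lemma 2.3. ∎
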